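\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\bd}{\bar\delta}
\newcommand{\ls}{\lesssim}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
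\numberwithin{equation}{section}

\title{Global and long time existence for the compressible Euler equations of Chaplygin gases with non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the 2D and 3D compressible Euler equations of Chaplygin gases, we consider perturbations of a rest state that are small in an unweighted Sobolev space. No symmetry and no rate of decay at infinity are assumed. We prove that the smooth solution is global if the flow is irrotational. In general it exists for a time at least $c_0/\delta$, where $\delta$ is the size of the solenoidal part of the initial velocity. The same argument gives global existence and scattering for the timelike minimal surface equation with small unweighted data in two and three space dimensions, where the Strichartz estimates do not suffice. The main ingredients are a bound for the good derivatives along all almost causal curves, a ghost weight built from the integral curves of the energy current, and a normal form for the particle flow.
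\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting of the problem and statement of the main results}

Let $d=2$ or $d=3$. We study the Cauchy problem
\begin{equation}\label{Euler}
\left\{
\begin{aligned}
&\p_t\rho+\dive(\rho u)=0,\\
&\p_t(\rho u)+\dive(\rho u\otimes u)+\nabla p=0,\\
&\rho(0,x)=\bar\rho+\rho^0(x),\quad u(0,x)=u^0(x),\qquad x\in\R^d,
\end{aligned}
\right.
\end{equation}
for a gas with density $\rho$, velocity $u$ and the Chaplygin pressure law
\begin{equation}\label{Chaplygin}
p(\rho)=P_0-\frac B\rho .
\end{equation}
After a change of units, $\bar\rho=B=1$ and the sound speed is $c=1/\rho$. In a direction $\omega$ the characteristic speeds are $u\cdot\omega$ and $u\cdot\omega\pm c$. The derivatives of the last two along their eigenvectors are multiples of $(\rho c)'$, which vanishes. Hence the system is totally linearly degenerate. It is a basic example for the following conjecture of Majda \cite[p.~89]{Majda}.

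\begin{conjecture}
For a totally linearly degenerate symmetric hyperbolic system in dimension $d\ge2$, data in $H^s(\R^d)$ with $s>\frac d2+1$ typically produce global smooth solutions, unless the solution itself blows up. In particular, no shocks form.
\end{conjecture}

The conjecture is stated in $H^s$, but the small data theory in two and three dimensions concerns localized data. An irrotational Chaplygin flow is governed by a quasilinear wave equation with null structure. For small data that are compactly supported, or small in weighted norms, global existence follows from Christodoulou \cite{Christodoulou} and Klainerman \cite{Klainerman} when $d=3$, and from Alinhac \cite{Alinhac} when $d=2$. Hou and Yin \cite{HY3,HY2} allowed non-zero vorticity. For $d=3$ they assume that $\sum_{k\le8}\|(\w x\nabla)^k(\rho^0,u^0)\|_{L^2}$ is small, and they bound the lifespan below by a multiple of the reciprocal of a weighted norm of $\curl u^0$.

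The situation is the same for the timelike minimal surface equation, which is equivalent to the irrotational problem by a change of variables found by Bordemann and Hoppe \cite{BH}. Brendle \cite{Brendle} and Lindblad \cite{Lindblad} proved global existence for small localized data. Stefanov \cite{Stefanov} treated unweighted $L^2$-based data when $d\ge4$, and radial data when $d=3$. For 3D equations with the null condition, Anderson and Pasqualotto \cite{AP} treated data localized near several distant points.

Localization is essential to the vector field method, since it gives the decay rate $t^{-(d-1)/2}$. A free wave with data in $H^s$ has no decay rate. Even the $L^2_tL^\infty_x$ estimate, which would control a cubic nonlinearity, is false for $d\le3$. It is the forbidden Strichartz endpoint when $d=3$, and one has only $L^4_tL^\infty_x$ when $d=2$. This leads to the question:

\medskip
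{\it Do global existence, and the lifespan bound in terms of the vorticity, hold for data that are small only in an unweighted Sobolev space?}
\medskip

We show that they do. Let $P_1=\nabla\Delta^{-1}\dive$ and $P_2={\rm Id}-P_1$ be the Helmholtz projections. Throughout the paper $N=16$, and
\begin{equation}\label{size}
\ve:=\|(\rho^0,u^0)\|_{H^N(\R^d)},\qquad \delta:=\|P_2u^0\|_{H^N(\R^d)}\le\ve .
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There are constants $\ve_0,c_0,M>0$ such that the following holds for \eqref{Euler}--\eqref{Chaplygin} whenever $\ve\le\ve_0$.

(i) If $\curl u^0=0$, there is a unique global solution $(\rho-1,u)\in C([0,\infty);H^N)$, and $\|(\rho-1,u)(t)\|_{H^N}\le M\ve$ for all $t\ge0$.

(ii) If $\curl u^0\not\equiv0$, there is a unique solution $(\rho-1,u)\in C([0,c_0/\delta];H^N)$. On this interval $\|(\rho-1,u)(t)\|_{H^N}\le M\ve$ and $\|P_2u(t)\|_{H^N}\le M\delta$.
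\end{theorem}

The proof also applies to the Lorentz invariant wave equations
\begin{equation}\label{wave}
\p_\alpha\big(\kappa(\p^\beta\phi\,\p_\beta\phi)\,\p^\alpha\phi\big)=0\qquad\text{in }\R^{1+d},
\end{equation}
where $\kappa$ is smooth near $0$, $\kappa(0)=1$, and indices are raised with ${\rm diag}(-1,1,\dots,1)$. The timelike minimal surface equation is the case $\kappa(Q)=(1+Q)^{-1/2}$.

\begin{theorem}\label{thm:wave}
Let $d\in\{2,3\}$. If $\|\p\phi(0)\|_{H^N}$ is sufficiently small, then \eqref{wave} has a unique global solution with $\p\phi\in C([0,\infty);H^N)$, and $\sup_t\|\p\phi(t)\|_{H^N}\ls\|\p\phi(0)\|_{H^N}$. Moreover, there is a solution $\phi_+$ of the linear wave equation such that $\|\p(\phi-\phi_+)(t)\|_{H^{N-1}}\to0$ as $t\to\infty$.
\end{theorem}

\subsection{Remarks and sketch of proof}

\begin{remark}
Theorem~\ref{thm:main}(i) gives the conclusion of Majda's conjecture for all small irrotational Chaplygin flows in $H^{16}$. The hypothesis is translation invariant. It allows infinitely many pulses, placed arbitrarily far apart, with square summable amplitudes. Higher regularity of the data persists by the local theory. We have not optimized $N$, and we make no claim about large data or about $s$ close to $\frac d2+1$.
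\end{remark}

\begin{remark}
For $d=3$, Hardy's inequality gives $\|P_2u^0\|_{L^2}\ls\||x|\curl u^0\|_{L^2}$. Thus Theorem~\ref{thm:main}(ii) removes all the weights from \cite[Theorem 1.1(ii)]{HY3}, at the price of more derivatives. The local theory gives only a time of order $1/\ve$ for such data. The time $1/\delta$ is the nonlinear time scale of the incompressible Euler equations. In view of the blowup results for those equations in the preprints \cite{OpenAI,ABC}, we do not expect a longer time in general for $d=3$, but we do not prove this.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main}(i) is false for polytropic gases, even for compactly supported data. See Sideris \cite{Sideris} and Klainerman, Wang, Yang and Yu \cite{KWYY}.
\end{remark}

We now describe the proof. The change of time of \cite{BH}, applied to the potential part of the velocity, turns \eqref{Euler} into \eqref{wave} with errors proportional to $\delta$. In the energy identity for \eqref{wave}, every error term can be written as a product of two null forms. We therefore need a global $L^2_{t,x}$ bound for null forms, of the kind proved by Klainerman and Machedon \cite{KM} for free waves. The bound must hold for the quasilinear equation, with no loss of derivatives in one of the two factors. We obtain it in two steps.

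The first step bounds the good derivatives of low order in $L^2$ along \emph{every} causal curve, however it bends. Here ``good'' refers to the direction of the curve, and not to a fixed cone as in \cite{Alinhac,HY3}. The reason for the bound is that a causal curve crosses each light cone at most once. This step uses the flat fundamental solution and loses derivatives.

The second step uses the top order energy current. Its integral curves are almost causal, and the square of the null form equals the energy density times the square of the good derivatives in the direction of the current, up to harmless errors. Integrating the first bound over these curves gives the null form estimate with no loss. This is a version of Alinhac's ghost weight \cite{Alinhac} in which the solution determines the weight. The idea of viewing a vector field as a superposition of curves is in Smirnov \cite{Smirnov}. A different physical space approach to null form estimates is given in \cite{KRT}. Ifrim and Tataru \cite{IT} combined lossless bilinear estimates with linear estimates that lose derivatives to treat non-localized data for quasilinear Schr\"odinger equations.

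Finally, the vorticity is transported by a velocity whose gradient is not known to be integrable in time. We use a local energy estimate and a normal form to show that the particle flow still has small deformation.

Section~\ref{sec:prelim} contains the algebra of null forms, the reduction of \eqref{Euler} and the ghost weight. The energy estimates are in Section~\ref{sec:energy}, and the estimates along curves are in Section~\ref{sec:curves}. Section~\ref{sec:vorticity} treats the vorticity. The theorems are proved in Section~\ref{sec:proof}.

\section{Some preliminaries}\label{sec:prelim}

\subsection{Null forms and good components}

Points of $\R^{1+d}$ are written $y=(s,x)$, and $\p_\alpha=\p/\p y^\alpha$. Greek indices run from $0$ to $d$, and $i,j,k$ as indices run from $1$ to $d$. For covectors $a=(a_0,\vec a)$ and $b=(b_0,\vec b)$, put
\[
Q(a,b)=-a_0b_0+\vec a\cdot\vec b,\qquad b^\sharp=(-b_0,\vec b),\qquad |a\wedge b|^2=\sum_{\alpha<\beta}(a_\alpha b_\beta-a_\beta b_\alpha)^2 .
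\]
We use $Q$ for vectors too. The norm $|b|$ is Euclidean, and $Z\cdot b=Z^\alpha b_\alpha$. The \emph{good components} of $b$ relative to a velocity $V\in\R^d$, $|V|\le2$, are measured by the seminorm
\begin{equation}\label{good}
|b|_V^2:=|\vec b+b_0V|^2+\big|1-|V|^2\big|\,b_0^2 .
\end{equation}
We always have $|b|_V\ls|b|$, and $|b|\ls|b|_V$ if $|V|\le\frac12$.

For finite families $\ba,\bb$ of covectors, let $|\ba|^2=\sum_{a\in\ba}|a|^2$ and
\[
J(\ba):=\sum_{a\in\ba}\big(\tfrac12|a|^2,-a_0\vec a\big)=:\tfrac12|\ba|^2\,(1,V(\ba)),\qquad
\cN(\ba,\bb)^2:=\sum_{a\in\ba,\,b\in\bb}\big(Q(a,b)^2+|a\wedge b|^2\big).
\]
Then $|V(\ba)|\le1$. We set $V(\ba)=0$ if $|\ba|=0$.

\begin{lemma}\label{lem:algebra}
We have
\begin{equation}\label{Nidentity}
\cN(\ba,\bb)^2=|\ba|^2|\bb|^2\big(1-V(\ba)\cdot V(\bb)\big)=|\bb|^2\sum_{a\in\ba}|a|^2_{V(\bb)},
\end{equation}
and
\begin{equation}\label{Nineq}
\cN(\ba,\ba)\cN(\bb,\bb)\le\cN(\ba,\bb)^2,\quad
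\cN(\ba,\ba)|\bb|\le2|\ba|\cN(\ba,\bb),\quad
|J(\bb)\cdot a|\le|\bb|\,\cN(a,\bb).
\end{equation}
\end{lemma}

\begin{proof}
Lagrange's identity gives $Q(a,b)^2+|a\wedge b|^2=|a|^2|b|^2-4a_0b_0\,\vec a\cdot\vec b$. For $|V|\le1$ we have $|a|_V^2=|a|^2+2a_0\vec a\cdot V$. Summing yields \eqref{Nidentity}. The three bounds in \eqref{Nineq} follow from \eqref{Nidentity} and, in order, from
\[
(1-|V|^2)(1-|V'|^2)\le(1-V\cdot V')^2,\quad 1-|V|^2\le2(1-V\cdot V'),\quad |a_0+\vec a\cdot V|\le|a|_V ,
\]
which hold for $|V|,|V'|\le1$. For the last one, write $a_0+\vec a\cdot V=(\vec a+a_0V)\cdot V+(1-|V|^2)a_0$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The reduced system and the standing assumptions}\label{sec:setting}

We treat \eqref{Euler} and \eqref{wave} in a common setting. For a small covector $q$, let
\[
G(q):=\kappa(Q(q,q))\,q^\sharp=\frac{\p\cL}{\p q},\qquad \cL(q):=\frac12\int_0^{Q(q,q)}\kappa .
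\]
Let $\Omega=\bigcup_{0\le t\le T}\Sigma_t\subset\R^{1+d}$ be a slab, where the $\Sigma_t$ are the level sets of a smooth function $t(y)$. Each $\Sigma_t$ is a graph over $\R^d_x$ and carries the measure $dx$. Let $D_\alpha=\p_\alpha+Y_\alpha^\beta\p_\beta$ be smooth vector fields on $\Omega$. Let $q$ be a smooth covector field such that $q$ and all its derivatives are continuous in $t$ with values in $L^2(dx)$ and vanish at spatial infinity.

For a word $a=(\alpha_1,\dots,\alpha_k)$ of length $|a|=k\ge0$, write $D^a=D_{\alpha_1}\cdots D_{\alpha_k}$, acting on components. Put
\[
\psi_a:=D^aq,\qquad S_a:=D^aG(q),\qquad \bA:=(\psi_a)_{|a|\le16},\qquad \bL:=(\psi_a)_{|a|\le8},
\]
\[
E(t):=\|\bA\|_{L^2(\Sigma_t)},\qquad
\cR:=\sum_{|a|\le16}\Big(|D_\alpha S_a^\alpha|+\sum_{\alpha,\beta}|D_\alpha\psi_{a,\beta}-D_\beta\psi_{a,\alpha}|\Big).
\]
For a solution of \eqref{wave} we take $t=s$, $Y=0$ and $q=d\phi$, and then $\cR=0$. In general we assume that, for some $\be>0$ and $\bd\ge0$,
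\begin{equation}\label{assume}
\begin{gathered}
|dt-ds|\le\tfrac1{10},\qquad |\p^bY|\le\bd\quad(|b|\le7),\\
\|\bL\|_{L^\infty(\Sigma_t)}\ls E(t)\le\be,\qquad \|\cR\|_{L^2(\Sigma_t)}\le\bd\be\qquad(0\le t\le T),
\end{gathered}
\end{equation}
and that
\begin{equation}\label{small}
\be,\ \bd\ \text{ and }\ \bd T\ \text{ are sufficiently small.}
\end{equation}
The threshold in \eqref{small} and all implicit constants depend only on $\kappa$ and on the implicit constant in \eqref{assume}. In particular they are independent of $T$. Note that $dy\approx dt\,dx$ and that each $\Sigma_t$ has slope at most $\frac19$.

A Lipschitz curve $s\mapsto(s,z(s))$ in $\Omega$, defined on an interval, is called \emph{admissible} if
\[
|\dot z|\le2\qquad\text{and}\qquad\int(|\dot z|-1)_+\,ds\le1 .
\]
Along such a curve $dt/ds\ge\frac12$, so the interval has length at most $2T$. Define
\begin{equation}\label{Cdef}
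g(V)^2:=\sum_{b\in\bL}|b|_V^2,\qquad \cC^2:=\sup_{\text{admissible curves}}\int g(\dot z)^2\,ds .
\end{equation}

\subsection{The Helmholtz decomposition and a change of time}

In this subsection $\p_t$ and $\nabla$ are the derivatives in the original coordinates $(t,x)$. Let $(\rho-1,u)\in C^\infty([0,T];H^\infty)$ solve \eqref{Euler}--\eqref{Chaplygin}, and put $v=P_1u$ and $w=P_2u$. We make the bootstrap assumptions
\begin{equation}\label{bootstrap}
\|(\rho-1,u)(t)\|_{H^N}\le M\ve,\qquad\|w(t)\|_{H^N}\le M\delta\qquad(0\le t\le T),
\end{equation}
where $M\ve$ is small. Define
\begin{equation}\label{frame}
\Lambda=\frac{1+\rho^{-2}-|v|^2}2,\quad q=\Big(1-\frac1\Lambda,\frac v\Lambda\Big),\quad
D_0=\frac{\p_t+w\cdot\nabla}\Lambda,\quad D_i=\nabla_i-v_iD_0 .
\end{equation}

\begin{lemma}\label{lem:reduction}
Under \eqref{bootstrap}, there is a time function $s$ such that \eqref{assume} holds in the coordinates $y=(s,x)$, with $\kappa(Q)=(1+Q)^{-1/2}$, $\be=CM\ve$ and $\bd=CM\delta$. Moreover,
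\begin{equation}\label{equiv}
E(t)\ls\|(\rho-1,u)(t)\|_{H^N},\qquad \sum_{k\le N}|\nabla^k(\rho-1,v)|\ls|\bA| .
\end{equation}
The constants do not depend on $M$ or $T$.
\end{lemma}

\begin{proof}
\emph{The equations.} The momentum equation is $\p_tu+u\cdot\nabla u=\frac12\nabla\rho^{-2}$. Put $\pi=-\Delta^{-1}\dive(w\cdot\nabla v+u\cdot\nabla w)$. Applying $P_1$ and $P_2$ gives
\begin{equation}\label{vw}
\p_tv=\nabla(\Lambda+\pi),\qquad \p_tw=-P_2(w\cdot\nabla v+u\cdot\nabla w).
\end{equation}
Hence
\[
\Lambda D_0\rho+\dive(\rho v)=0,\qquad \Lambda D_0v-\nabla\Lambda=f:=P_2(w\cdot\nabla v)-P_1(u\cdot\nabla w).
\]
We have $1+Q(q,q)=(\rho\Lambda)^{-2}$, so $G(q)=(\rho(1-\Lambda),\rho v)$. Therefore
\begin{equation}\label{divG}
D_\alpha G^\alpha(q)=(1-2\Lambda-|v|^2)D_0\rho-\rho D_0\big(\Lambda+\tfrac12|v|^2\big)=0 .
\end{equation}
Using $\curl v=0$, we also find
\begin{equation}\label{curlq}
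\begin{aligned}
&D_0q_i-D_iq_0=\Lambda^{-2}f_i,&& D_iq_j-D_jq_i=\Lambda^{-2}(v_jf_i-v_if_j),\\
&[D_0,D_i]=-\Lambda^{-1}(f_iD_0+\nabla_iw\cdot\nabla),\quad&&[D_i,D_j]=v_j[D_0,D_i]-v_i[D_0,D_j].
\end{aligned}
\end{equation}

\emph{The energy.} At a fixed time let $\|F\|_k=\sum_{l\le k}\|\p_t^lF\|_{H^{k-l}}$. Since $d\le3$,
\begin{equation}\label{product}
\|FF'\|_k\ls\|F\|_{k_1}\|F'\|_{k_2}\qquad\text{if }k\le k_1,\ k\le k_2,\ k+2\le k_1+k_2 .
\end{equation}
Induction on the number of time derivatives in \eqref{Euler} and \eqref{vw} gives $\|(\rho-1,u)\|_N\ls\|(\rho-1,u)\|_{H^N}$ and $\|w\|_N\ls M\delta$. Also $\|D_\alpha F\|_{k-1}\ls\|F\|_k$ for $1\le k\le N$. This proves the first bound in \eqref{equiv}, and shows that $|\bL|\ls M\ve$.

Conversely, $(\rho-1,v)$ is a smooth function of $q$ that vanishes at $q=0$, and $\nabla_i=D_i+v_iD_0$. In a product of derivatives of $q$ of total order at most $16$, all factors but one belong to $\bL$. This gives the second bound in \eqref{equiv}. In the same way $|\nabla^k\bL|\ls|\bA|$ for $k\le2$, so $\|\bL\|_{L^\infty(\Sigma_t)}\ls E(t)$.

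\emph{The error $\cR$.} If $\curl v'=0$ and $\dive w'=0$, then
\[
P_2(w'\cdot\nabla v')=-P_2(v'_j\nabla w'_j),\qquad P_1(u'\cdot\nabla w')=P_1(w'\cdot\nabla u'-w'\dive u').
\]
Thus, after applying the Leibniz rule to $f$, we may put the gradient on the factor with fewer derivatives. This gives $\|f\|_N\ls\|w\|_N\|u\|_N\ls M^2\delta\ve$. By \eqref{curlq}, $[D_\alpha,D_\beta]=C_{\alpha\beta}^\nu D_\nu$ with $\|C_{\alpha\beta}^\nu\|_{N-1}\ls M\delta$.

Now apply $D^a$, $|a|\le N$, to \eqref{divG} and to the first line of \eqref{curlq}. The commutators are sums of terms $(D^bC_{\alpha\beta}^\nu)D^cG(q)$ and $(D^bC_{\alpha\beta}^\nu)D^cq$ with $|b|+|c|\le N$ and $|c|\ge1$. By \eqref{product}, $\|\cR\|_{L^2}\ls M^2\delta\ve$.

\emph{The time function.} Choose $\phi^0$ with $\nabla\phi^0=v(0)$, and set $s=\phi^0(x)+\int_0^t(\Lambda+\pi)\,dt'$. By \eqref{vw},
\[
ds=(\Lambda+\pi)\,dt+v\cdot dx .
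\]
The space-time derivatives of $w\cdot\nabla v+u\cdot\nabla w$ of order at most $7$ are $O(M\delta)$ in $L^1\cap H^2$. Since $|\xi|^{-1}$ is locally integrable for $d\ge2$, Fourier inversion shows that the same derivatives of $\pi$ are $O(M\delta)$ in $L^\infty$. Thus $(t,x)\mapsto(s,x)$ is a diffeomorphism onto a slab, and $|dt-ds|\ls M\ve$. Applying $D_\alpha$ to $s$ and $x$ gives $Y_0=\Lambda^{-1}(\pi+w\cdot v,\,w)$ and $Y_i=-v_iY_0$. The bound for $Y$ in \eqref{assume} follows.
\end{proof}

\subsection{A ghost weight adapted to a current}

\begin{lemma}\label{lem:ghost}
Let $J=(J^0,\vec J)$ be a smooth vector field on $\Omega$ with $|\vec J|\le2J^0$. Assume that $J$ vanishes at spatial infinity, that it is continuous in $t$ with values in $L^1(dx)$, and that $\p J\in L^1(\Omega)$. Let $H\ge0$ be a bounded Borel function with $\int H\,ds\le A$ along every integral curve of $J/J^0$ in $\{J^0>0\}$. Then
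\[
\int_\Omega HJ^0\,dy\ls A\Big(\int_{\Sigma_0}J^0\,dx+\|\p_\alpha J^\alpha\|_{L^1(\Omega)}\Big).
\]
\end{lemma}

\begin{proof}
On the open set $O=\{J^0>0,\ 0<t<T\}$, let $W(y)$ be the integral of $H$ along the maximal forward integral curve from $y$. Then $0\le W\le A$, and $J^\alpha\p_\alpha W=-HJ^0$ along each curve. Local coordinates that straighten the flow show that
\[
\p_\alpha(WJ^\alpha)=W\p_\alpha J^\alpha-HJ^0\qquad\text{in }\mathcal D'(O).
\]
Test this identity with $\zeta(t)\theta(J^0/\nu)$. Here $\theta$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$, and $\zeta\in C_c^\infty(0,T)$ rises to $1$ near $t=0$ and falls to $0$ near $t=T$. The term containing $\theta'$ is bounded by $CA\int_{0<J^0\le2\nu}|\p J|\,dy$, which tends to $0$ as $\nu\to0$. Since $0\le J\cdot dt\le2J^0$, the falling part of $\zeta$ has a favorable sign. The rising part contributes at most $CA\int_{\Sigma_0}J^0dx$ in the limit $\zeta\to1$.
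\end{proof}

\section{Energy estimates}\label{sec:energy}

In Sections~\ref{sec:energy}, \ref{sec:curves} and \ref{sec:LED} we work in the setting of Section~\ref{sec:setting}, under \eqref{assume} and \eqref{small}. We abbreviate
\[
V=V(\bA),\qquad g=g(V),\qquad \cN=\cN(\bL,\bA),\qquad \ve_1=E(0)+(\bd T)^{1/2}\be\le2\be .
\]
By \eqref{Nidentity},
\begin{equation}\label{Ng}
\cN=g\,|\bA|,\qquad g\ls|\bL|\ls\be .
\end{equation}

\subsection{The modified energy-momentum tensor}

A \emph{null triple} is a vector $Z=\beta\,Q(b_1,b_2)\,b_3^\sharp$, where $|\beta|\ls1$, the covectors $b_1,b_2,b_3$ belong to $\bA$, and at least two of them belong to $\bL$. Every null triple satisfies
\begin{equation}\label{triple}
|Q(b_1,b_2)|\le\cN,\qquad |Z|\ls\be\,\cN,\qquad |Z\cdot\psi|\ls\cN^2\ \ (\psi\in\bA),\qquad |Q(Z,J(\bA))|\ls|\bA|\,\cN^2 .
\end{equation}
The first bound is clear. By the last inequality in \eqref{Nineq}, the others follow from
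\[
|Q(b_1,b_2)|\,|b_3|\le2|\bL|\,\cN,\qquad |Q(b_1,b_2)|\,\cN(b_3,\bA)\le\cN^2 .
\]
These two inequalities are immediate if $b_3\in\bL$. Otherwise $|Q(b_1,b_2)|\le\cN(\bL,\bL)$, and they follow from the first two inequalities in \eqref{Nineq}.

\begin{lemma}\label{lem:tensor}
Let $|a|\le16$. Then $Z_a:=S_a-\psi_a^\sharp$ is a sum of null triples. There is a function $\cL_a=\frac12Q(\psi_a,\psi_a)+O(\cN^2)$ such that the tensor $\Theta^\alpha_{a,\beta}:=S_a^\alpha\psi_{a,\beta}-\delta^\alpha_\beta\cL_a$ satisfies
\begin{equation}\label{divTheta}
|D_\alpha\Theta^\alpha_{a,\beta}|\ls\cN^2+\cR|\bA| .
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule, $Z_a=D^a\big((\kappa(Q(q,q))-1)q^\sharp\big)$ is a sum of terms
\begin{equation}\label{terms}
F(Q(q,q))\,Q(\psi_{a_1},\psi_{a_2})\cdots Q(\psi_{a_{2l-1}},\psi_{a_{2l}})\,\psi^\sharp_{a_{2l+1}},\qquad l\ge1,
\end{equation}
with $F$ smooth and $|a_1|+\dots+|a_{2l+1}|=|a|$. A term \eqref{terms} is a null triple whenever each factor has order at most $16$ and the total order is at most $17$. Indeed, at most one factor then lies outside $\bL$, and we keep that factor among $b_1,b_2,b_3$.

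Let $|a|\ge1$ and drop the subscript $a$. The matrix $h=\p G/\p q$ is symmetric, and $h\psi=\kappa\psi^\sharp+2\kappa'Q(q,\psi)q^\sharp$. Write $S=h\psi+R$. Then $R$ consists of the terms \eqref{terms} whose factors all have order less than $|a|$. Hence $h\psi-\psi^\sharp$, $(D_\beta h)\psi$, $R$ and $D_\beta R$ are sums of null triples. Put $\cL_a=\frac12(h\psi)\cdot\psi+R\cdot\psi$. Then
\[
D_\alpha\Theta^\alpha_\beta=(D_\alpha S^\alpha)\psi_\beta+S^\alpha(D_\alpha\psi_\beta-D_\beta\psi_\alpha)-\tfrac12\big((D_\beta h)\psi\big)\cdot\psi-(D_\beta R)\cdot\psi ,
\]
and the claims follow from \eqref{triple}. For $|a|=0$ take $\cL_a=\cL(q)$. The same identity then holds without the last two terms.
\end{proof}

\subsection{The energy current and the null form estimate}

Define
\[
\hat J^\alpha:=-\sum_{|a|\le16}\Theta^\alpha_{a,0},\qquad \tilde J^\beta:=\hat J^\beta+Y^\beta_\alpha\hat J^\alpha .
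\]

\begin{lemma}\label{lem:speed}
We have $\tilde J^0\approx|\bA|^2$ and
\begin{equation}\label{divJ}
|\p_\alpha\tilde J^\alpha|\ls\cN^2+\cR|\bA|+\bd|\bA|^2 .
\end{equation}
Where $|\bA|>0$, write $\tilde J=\tilde J^0(1,\tilde V)$. Then $|\tilde V|\le2$, and for every covector $b$,
\begin{equation}\label{speed}
(|\tilde V|-1)_+\ls g^2+\bd,\qquad |b|_V^2\ls|b|_{\tilde V}^2+(g^2+\bd)|b|^2,\qquad g^2\ls g(\tilde V)^2+\bd .
\end{equation}
\end{lemma}

\begin{proof}
Since $\p_\beta\tilde J^\beta=D_\alpha\hat J^\alpha+(\p_\beta Y_\alpha^\beta)\hat J^\alpha$, the bound \eqref{divJ} follows from \eqref{divTheta}. Let $J=J(\bA)$. By Lemma~\ref{lem:tensor}, $\hat J=J-\sum_a\psi_{a,0}Z_a+O(\cN^2)$. Hence \eqref{triple} and \eqref{Ng} give
\[
|\tilde J-J|\ls(\be g+\bd)|\bA|^2,\qquad |Q(J,\tilde J-J)|\ls(g^2+\bd)|\bA|^4 .
\]
The first bound shows that $\tilde J^0\approx|\bA|^2$ and $|\tilde V-V|\ls g+\bd$. Expanding $Q(\tilde J,\tilde J)$ and using both bounds, we obtain
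\[
|\tilde V|^2-1=(J^0/\tilde J^0)^2\,(|V|^2-1)+O(g^2+\bd).
\]
As $|V|\le1$, the first two inequalities in \eqref{speed} follow. For the third, sum the second over $b\in\bL$ and absorb the term $\be^2g^2$.
\end{proof}

\begin{lemma}\label{lem:energy}
There is a constant $c_1>0$ such that the following holds if $\cC\le c_1$. Every integral curve of $(1,\tilde V)$ is admissible, and $\int(g^2+\bd)\,ds\ls1$ along it. Moreover,
\begin{equation}\label{energy}
\sup_{0\le t\le T}E(t)+\|\cN\|_{L^2(\Omega)}\ls\ve_1 ,
\end{equation}
and for every bounded Borel function $H\ge0$,
\begin{equation}\label{transfer}
\int_\Omega H|\bA|^2\,dy\ls\ve_1^2\,\sup\int H\,ds ,
\end{equation}
where the supremum is over the integral curves of $(1,\tilde V)$.
\end{lemma}

\begin{proof}
On an admissible arc of an integral curve, \eqref{speed} gives
\[
\int(|\tilde V|-1)_+\,ds\ls\int(g^2+\bd)\,ds\ls\cC^2+\bd T .
\]
If $c_1$ and $\bd T$ are small, the left side is at most $\frac12$. By continuity in the endpoints of the arc, the whole curve is admissible and satisfies these bounds.

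Let $\cM=E(0)^2+\|\p_\alpha\tilde J^\alpha\|_{L^1(\Omega)}$, which is finite. By \eqref{Ng} and Lemma~\ref{lem:ghost} with $H=g^2$,
\[
\|\cN\|_{L^2(\Omega)}^2\ls(\cC^2+\bd T)\,\cM .
\]
By \eqref{divJ} and \eqref{assume}, $\cM\ls\ve_1^2+\|\cN\|^2_{L^2(\Omega)}$. Hence $\cM\ls\ve_1^2$. The flux of $\tilde J$ through $\Sigma_t$ is comparable to $E(t)^2$, so the divergence theorem gives $E(t)^2\ls\cM$. This proves \eqref{energy}, and Lemma~\ref{lem:ghost} gives \eqref{transfer}.
\end{proof}

\section{Estimates of the good components along curves}\label{sec:curves}

\subsection{Curves and light cones}

For two points $y=(s,x)$ and $y'=(s',x')$, put
\[
\tau=s-s',\qquad\sigma=\tau-|x-x'|,\qquad\omega=\frac{x-x'}{|x-x'|},\qquad\ell=(1,-\omega).
\]
If $x=x'$, let $\omega$ be a fixed unit vector. For a velocity $U$ with $|U|\le2$, define
\[
m(y,y';U):=\w\sigma^{-3/2}|\ell|_U^2+\w\tau^{-3/2}.
\]

\begin{lemma}\label{lem:crossing}
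If one of the points $y,y'$ is fixed and the other runs over an admissible curve $z$, then the integral of $m(y,y';\dot z)$ along the curve is $O(1)$. If $\cC\le c_1$, then for every $y$,
\begin{equation}\label{Alinhac}
\int_\Omega m(y,y';V(y'))\,|\bA(y')|^2\,dy'\ls\ve_1^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{good}, $|\ell|_{\dot z}^2=2(1-\omega\cdot\dot z)+2(|\dot z|^2-1)_+$. Almost everywhere along the curve, $1-\omega\cdot\dot z$ equals $\dot\sigma$ if $y$ moves, and $-\dot\sigma$ if $y'$ moves. Since $\w\sigma^{-3/2}$ has a bounded primitive and $\w\tau^{-3/2}$ is integrable, the first claim follows. By \eqref{speed}, $m(y,y';V)\ls m(y,y';\tilde V)+g^2+\bd$. Now \eqref{Alinhac} follows from Lemma~\ref{lem:energy}.
\end{proof}

\subsection{A pointwise estimate}

\begin{lemma}\label{lem:kernel}
Let $\eta\in C^2(\R^{1+d})$ be supported in $\{|x|\le s\le1\}$. Let $\theta$ be a smooth covector field and $Z$ a smooth vector field on $\Omega$. Assume that both vanish near $\Sigma_0$, and extend them by zero below $\Sigma_0$. Put
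\[
F=\p^\alpha\theta_\alpha+\p_\alpha Z^\alpha,\qquad F_{\alpha\beta}=\p_\alpha\theta_\beta-\p_\beta\theta_\alpha,\qquad \mathcal F=|F|+\sum_{\alpha,\beta}|F_{\alpha\beta}| .
\]
Then for $y\in\Omega$ and $|U|\le2$,
\begin{equation}\label{pointwise}
|\eta*\theta(y)|_U\ls\int_{\sigma\ge0}\frac1{\w\tau^{\frac{d-1}2}\w\sigma^{\frac12}}
\Big\{\frac{|\ell|_U}{\w\sigma}\big(\mathcal F+|Z\cdot\ell|\big)+\frac{\mathcal F+|Z|}{\w\tau}\Big\}\,dy' .
\end{equation}
\end{lemma}

\begin{proof}
The part of the backward light cone of $y$ above $\Sigma_0$ is a compact subset of $\Omega$, so all the convolutions below are defined. We regard $\tau,\sigma,\ell$ as functions of $y-y'$, whose spatial part we call $x$ in this proof. Let $k=\w\tau^{-\frac{d-1}2}\w\sigma^{-\frac12}$ for $\sigma\ge0$, and $k=0$ otherwise.

Let $K$ be the forward solution of $\p^\alpha\p_\alpha K=\eta$. The Poisson and Kirchhoff formulas give $|K|\ls k$. Let $\Gamma$ run over the translations, rotations, boosts and the scaling field. Then $\Gamma K$ and $\Gamma\Gamma K$ are forward solutions with bounded sources supported in the same set, so they are also $O(k)$. In the forward cone we have the standard inequality (see \cite[Chapter VI]{Hormander})
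\[
\w\sigma|\p\varphi|+\w\tau|\p\varphi-\ell\,\p_0\varphi|\ls\sum_\Gamma|\Gamma\varphi| .
\]
Write $\simeq$ for equality of kernels up to $O(k/\w\tau)$. Then
\[
|\p K|+|\p^2K|\ls k/\w\sigma,\qquad\p_\alpha K\simeq\ell_\alpha\p_0K,\qquad\p_\alpha\p_\beta K\simeq\ell_\alpha\ell_\beta\p_0^2K .
\]
Put $K_j=-\frac{x_j}{1+\tau}K$. Since $|\ell_j+\frac{x_j}{1+\tau}|\ls\w\sigma/\w\tau$, we also have $\p_\alpha K_j\simeq\ell_\alpha\ell_j\p_0K$.

Now $\p^\alpha\p_\alpha\theta_\beta=\p_\beta F-\p_\beta\p_\alpha Z^\alpha+\p^\alpha F_{\alpha\beta}$, and therefore
\begin{equation}\label{represent}
\eta*\theta_\beta=\p_\beta K*F-\p_\beta\p_\alpha K*Z^\alpha+\p^\alpha K*F_{\alpha\beta}.
\end{equation}
We claim that, up to an error $O\big((k/\w\tau)*\mathcal F\big)$, the last term equals $-(\ell_\beta\ell_j\p_0K)*F_{0j}$. This is clear for $\beta=0$. For $\beta=i$ the term is $-\p_0K*F_{0i}+\p_jK*F_{ji}$. Using $\p_0F_{ji}=\p_jF_{0i}-\p_iF_{0j}$, we obtain, up to the same error,
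\[
\p_jK*F_{ji}\simeq\p_0K_j*F_{ji}=\p_jK_j*F_{0i}-\p_iK_j*F_{0j}\simeq\p_0K*F_{0i}-(\ell_i\ell_j\p_0K)*F_{0j}.
\]
This proves the claim. Thus the main part of each integrand in \eqref{represent} is a scalar multiple of the covector $\ell$, and \eqref{pointwise} follows.
\end{proof}

\subsection{The main a priori estimate}

\begin{proposition}\label{prop:main}
Under \eqref{assume} and \eqref{small}, we have $\cC\ls\ve_1$, and all the conclusions of Lemma~\ref{lem:energy} hold.
\end{proposition}

\begin{proof}
Let $\cC(T')$ be the quantity \eqref{Cdef} for the slab $\{0\le t\le T'\}$. Since $\bL$ is bounded, $\cC(T')$ is continuous in $T'$ and vanishes at $T'=0$. As $\ve_1\le2\be$ is small, it suffices to prove $\cC\ls\ve_1$ under the assumption $\cC\le c_1$.

Fix an admissible curve $z$. Its part in $\{t\le3\}$ contributes $O(\sup_tE(t)^2)=O(\ve_1^2)$ to \eqref{Cdef}. So we may assume that it lies in $\{t\ge3\}$.

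\medskip\noindent\emph{Step 1: averages.} We show that for $\eta$ as in Lemma~\ref{lem:kernel} and $|a|\le15$,
\begin{equation}\label{average}
\int|\eta*\psi_a|_{\dot z}^2\,ds\ls\ve_1^2 .
\end{equation}
Let $\chi(t)$ vanish near $t=0$ and equal $1$ for $t\ge1$. Apply Lemma~\ref{lem:kernel} with $\theta=\chi\psi_a$ and $Z=\chi Z_a$. Then $\eta*\theta=\eta*\psi_a$ on the curve, and $F=\p_\alpha(\chi S_a^\alpha)$. Since $|a|\le15$, we have $|\p\psi_a|+|\p S_a|\ls|\bA|$. Hence $\mathcal F\ls\cR+(\bd+|\chi'|)|\bA|$, and
\[
\int_0^T\|\mathcal F\|_{L^2(\Sigma_t)}\,dt\ls\bd T\be+\sup_tE(t)\ls\ve_1 .
\]
By the first bound in \eqref{triple} and by \eqref{Nidentity},
\[
|Z|\ls\cN|\bA|,\qquad|Z\cdot\ell|\ls\cN\,\cN(\ell,\bA)=\cN\,|\ell|_V|\bA| .
\]
Write $m_z=m(y,y';\dot z(s))$ and $m_V=m(y,y';V(y'))$. Since $\sigma\le\tau$ and $d\ge2$, \eqref{pointwise} implies $|\eta*\psi_a(y)|_{\dot z}\ls I_1+I_2$, where
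\[
I_1=\int_{\sigma\ge0}\w\tau^{-\frac{d-1}2}\w\sigma^{-\frac34}\,m_z^{1/2}\mathcal F\,dy',\qquad
I_2=\int_\Omega m_z^{1/2}\cN\cdot m_V^{1/2}|\bA|\,dy' .
\]

On $\Sigma_{t'}$ use polar coordinates centered at $x$. Along each ray $\sigma$ decreases at a rate at least $\frac89$, and $|x-x'|\le\tau$ where $\sigma\ge0$. Therefore
\[
\int_{\Sigma_{t'}\cap\{\sigma\ge0\}}\w\tau^{1-d}\w\sigma^{-3/2}\,dx'\ls1,\qquad\text{so}\qquad
I_1\ls\int_0^T\Big(\int_{\Sigma_{t'}}m_z\mathcal F^2\,dx'\Big)^{1/2}dt' .
\]
By \eqref{Alinhac}, $I_2^2\ls\ve_1^2\int_\Omega m_z\cN^2\,dy'$. Lemma~\ref{lem:crossing} gives $\int m_z\,ds\ls1$ for each $y'$. Hence Minkowski's inequality, Fubini's theorem and \eqref{energy} give $\|I_1\|_{L^2(ds)}\ls\ve_1$ and $\|I_2\|_{L^2(ds)}\ls\ve_1^2$. This proves \eqref{average}.

\medskip\noindent\emph{Step 2: removal of the average.} We use Sobolev's integral representation. Take $\vartheta\in C_c^\infty(\{|x|<s<1\})$ with integral $1$. Expand a function $\varphi(y)$ by Taylor's formula at $y-y'$, and integrate against $\vartheta(y')$. This gives $\varphi=\sum_{|b|\le7}\eta_b*\p^b\varphi$, where
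\[
\eta_b(y)=\frac{y^b}{b!}\vartheta(y)\quad(|b|<7),\qquad
\eta_b(y)=\frac{7y^b}{b!}\int_0^1\vartheta(y/\lambda)\,\lambda^{-d-2}\,d\lambda\quad(|b|=7).
\]
The kernels with $|b|=7$ are smooth away from the origin and homogeneous of degree $6-d\ge3$ near it. So every $\eta_b$ is as in Lemma~\ref{lem:kernel}.

Take $\varphi=\psi_a$ with $|a|\le8$. By \eqref{assume}, $\p^b\psi_a=\psi_{a'}+O(\bd|\bA|)$ for a word $a'$ with $|a'|\le15$. The first term is covered by \eqref{average}. The convolution of the second with $\eta_b$ is $O(\bd\be)$ at each point, so its $L^2(ds)$ norm is $O(\bd\be T^{1/2})=O(\ve_1)$. Hence $\cC\ls\ve_1$.
\end{proof}

\section{Estimates of the vorticity}\label{sec:vorticity}

This section is needed only for Theorem~\ref{thm:main}(ii).

\subsection{Local energy estimates at top order}\label{sec:LED}

\begin{lemma}\label{lem:LED}
Assume \eqref{assume} and \eqref{small}. Let $z:\R\to\R^d$ be Lipschitz, with $|\dot z|\le\frac12$ and $\int|\dot z|^2ds\le1$. Then
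\[
\sup_{x_0\in\R^d}\int_{\Omega\cap\{|x-z(s)-x_0|\le1\}}|\bA|^2\,dy\ls\be^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal I_n$ be the same supremum with $\sum_{|a|=n}|\psi_a|^2$ in place of $|\bA|^2$. The part in $\Omega$ of each translate of $z$ is admissible, and $|q|\ls|q|_{\dot z}$ on it. Hence $\mathcal I_0\ls\cC^2\ls\be^2$. It remains to prove $\mathcal I_n\ls\mathcal I_{n-1}+\be^2$ for $1\le n\le16$.

Let $|a|=n$ and $D^a=D_\nu D^{a'}$. Put $\varphi=\psi_{a',\nu}$ and drop the subscript $a$. By the definition of $\cR$, $D_\beta\varphi=\psi_\beta+O(\cR)$. Let $r=\w{x-z(s)-x_0}$. We use the current of Morawetz type \cite{Morawetz}
\[
\mathcal K^\alpha=\Theta^\alpha_j\,\p_jr+\tfrac12(\Delta r)\,\varphi S^\alpha-\tfrac14\varphi^2\,\delta^\alpha_j\p_j\Delta r ,
\]
where $\Delta=\p_j\p_j$. The Hessian of $r$ lies between $r^{-3}I$ and $I$. Let $\mathcal B=(\p_j\p_kr)\psi_j\psi_k$.

We compute $D_\alpha\mathcal K^\alpha$ using Lemma~\ref{lem:tensor}, \eqref{triple} and $\p_0r=-\dot z_k\p_kr$. The terms $\frac12(\Delta r)Q(\psi,\psi)$ cancel, and so do the terms $\frac12\varphi\psi_j\p_j\Delta r$. What remains is
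\[
D_\alpha\mathcal K^\alpha=\mathcal B-\tfrac14\varphi^2\Delta^2r
+O\Big((\cN+|\dot z||\bA|)\big(\mathcal B^{1/2}+r^{-2}|\varphi|\big)+\cN^2+\cR|\bA|+\bd|\bA|^2\Big).
\]
Since $|\mathcal K|\ls|\bA|^2$, the integral of the left side over $\Omega$ is $O(\be^2)$. By \eqref{transfer}, $\int_\Omega|\dot z|^2|\bA|^2dy\ls\be^2$. We have $\Delta^2r=-15r^{-7}$ for $d=3$, and $\Delta^2r=O(r^{-3})$ for $d=2$. In both cases $|\Delta^2r|+r^{-4}\ls r^{-d-1}$. Young's inequality and \eqref{energy} now give
\[
\int_\Omega r^{-3}|\vec\psi_a|^2\,dy\le\int_\Omega\mathcal B\,dy\ls\be^2+\int_\Omega r^{-d-1}\varphi^2\,dy\ls\be^2+\mathcal I_{n-1}.
\]
The time components reduce to the spatial ones, because
\[
D_i\psi_{a',0}=D_0\psi_{a',i}+O(\cR),\qquad D_0\psi_{a',0}=D_i\psi_{a',i}+O(\cN+\cR),
\]
and $\|\cN+\cR\|_{L^2(\Omega)}\ls\be$. This completes the induction.
\end{proof}

\subsection{The particle flow}

We return to the coordinates $(t,x)$.

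\begin{lemma}\label{lem:vorticity}
Assume \eqref{bootstrap}, with $M\ve$ and $M\delta T$ sufficiently small. Then $\|w(t)\|_{H^N}\ls\|w(0)\|_{H^N}$ for $0\le t\le T$, with a constant independent of $M$ and $T$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:reduction} and Proposition~\ref{prop:main} apply. Let $X(t,\bar x)$ be the flow of $u$, and let $\Xi=\p X/\p\bar x$. Then $\p_t\Xi=(\nabla u\circ X)\,\Xi$, where $\nabla u$ is the Jacobian matrix. Put $\mu=\be+\bd T$.

\medskip\noindent\emph{Step 1: norms near a trajectory.} Fix a label $\bar x_0$, and let $z(t)=X(t,\bar x_0)$. In the coordinates $(s,x)$ this curve has small speed, so $|v|\ls|q|\ls g(dz/ds)$ on it. Therefore
\[
\int_0^T|z'(t)|^2dt\ls\cC^2+\bd^2T\ls\mu^2 .
\]
For $e=1,2$ define
\[
[F]_{e,k}:=\sup_{x_0\in\R^d}\Big(\int_0^T\|F(t)\|^e_{H^k(B(z(t)+x_0,1))}\,dt\Big)^{1/e}.
\]
Parametrize the curve $t\mapsto(t,z(t)+x_0)$ by $s$, and extend its spatial part by constants. It satisfies the hypotheses of Lemma~\ref{lem:LED}. Its tube of radius $1$ in the coordinates $(t,x)$ lies in its tube of radius $2$ in the coordinates $(s,x)$. Hence \eqref{equiv} and \eqref{bootstrap} give
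\begin{equation}\label{LE}
[(\rho-1,u)]_{2,N}\ls\be+\bd T^{1/2}\ls\mu,\qquad[\nabla w]_{1,N-1}\ls\mu .
\end{equation}
Note that $[FF']_{1,k}\ls[F]_{2,k}[F']_{2,k}$ for $k\ge2$. These norms are invariant under spatial translations, so convolution with an integrable kernel is bounded on them.

\medskip\noindent\emph{Step 2: a normal form.} Let ${\rm Id}=\sum_{n\ge0}\Pi_n$ be a smooth frequency decomposition, with $\Pi_0$ supported in $|\xi|\ge\frac12$ and $\Pi_n$ supported in $|\xi|\approx2^{-n}$ for $n\ge1$. Put
\[
R_n=\nabla^2\Delta^{-1}\Pi_n,\qquad B_n=-R_n(\rho-1),\qquad A_n=R_n\dive u .
\]
Then $\nabla v=\sum_nA_n$. The continuity equation gives
\[
(\p_t+u\cdot\nabla)B_n=A_n+r_n,\qquad r_n:=R_n\dive((\rho-1)u)+u\cdot\nabla B_n .
\]
For $n\ge1$, the kernels of $R_n$ and $2^n\nabla R_n$ are bounded in $L^1$. The kernel of $R_0$ is the sum of a Schwartz function and a compactly supported kernel that is bounded on $L^2$. Hence \eqref{LE} and Bernstein's inequality give
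\begin{equation}\label{dyadic}
[B_n]_{2,N}\ls\mu,\qquad[A_n]_{2,N-1}+[r_n]_{1,N-1}\ls2^{-n}\mu,\qquad\|B_n(t)\|_{H^N_{\rm ul}}\ls2^{-n}\mu .
\end{equation}
Here $H^k_{\rm ul}$ denotes the supremum of the $H^k$ norms over all unit balls. For $k\ge2$ it is an algebra norm.

The first bound in \eqref{dyadic} is not summable in $n$. For this reason we use the ordered products
\[
\Phi_{-1}=I,\qquad\Phi_n=(I-B_n)\cdots(I-B_0),\qquad L_n=\lim_{l\to\infty}(I-B_l)\cdots(I-B_{n+1}),
\]
and $\Phi=L_n\Phi_n$, which does not depend on $n$. By the last bound in \eqref{dyadic}, the limits exist and all these matrices are $I+O(\mu)$ in $H^N_{\rm ul}$. By the first bound, $[\Phi_n-I]_{2,N}\ls(n+1)\mu$.

At each time $A_n$ and $r_n$ are $O(2^{-n})$ in $H^{N-1}$, so we may differentiate the product term by term. We obtain
\begin{align*}
\Psi&:=(\p_t+u\cdot\nabla)\Phi+\Phi\nabla u\\
&=\Phi\nabla w+\sum_{n\ge0}L_n\big\{(\Phi_n-I)A_n-A_n(\Phi_{n-1}-I)-r_n\Phi_{n-1}\big\}.
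\end{align*}
Consequently
\begin{equation}\label{Psi}
[\Psi]_{1,N-1}\ls\mu+\sum_{n\ge0}(n+1)2^{-n}\mu\ls\mu .
\end{equation}

\medskip\noindent\emph{Step 3: the deformation.} By construction,
\[
\p_t\big((\Phi\circ X)\,\Xi\big)=(\Psi\circ X)\,\Xi .
\]
Suppose that $\Xi-I$ is smaller than a fixed small constant in $H^{N-1}(B(\bar x_0,1))$ up to some time. Then $X$ is a bi-Lipschitz map of this ball into $B(z(t),2)$. By the chain rule, composition with $X$ is bounded from $H^{N-1}(B(z(t),2))$ to $H^{N-1}(B(\bar x_0,1))$. Integrating in time and using \eqref{Psi}, we find $\|\Xi-I\|_{H^{N-1}(B(\bar x_0,1))}\ls\mu$. By continuity this holds on all of $[0,T]$. Since $\bar x_0$ is arbitrary,
\begin{equation}\label{deformation}
\|\Xi(t)-I\|_{H^{N-1}_{\rm ul}}\ls\mu\qquad(0\le t\le T).
\end{equation}

\medskip\noindent\emph{Step 4: the solenoidal part.} Weber's formula states that $\Xi^T(u\circ X)-u(0)$ is a gradient. It implies
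\[
w(t)=P_2\big\{(\Xi^{-T}w(0))\circ X^{-1}\big\}.
\]
Its curl is Cauchy's formula $\varpi\circ X=\Xi^{-T}\varpi(0)\,\Xi^{-1}$, where $\varpi=\nabla u-(\nabla u)^T$. By \eqref{deformation}, multiplication by $\Xi^{-1}$ is bounded on $H^k$ for $0\le k\le N-1$. Moreover, the gradient in $x$ is $\Xi^{-T}\nabla_{\bar x}$. Hence $\|w(t)\|_{L^2}\ls\|w(0)\|_{L^2}$ and $\|\varpi(t)\|_{H^{N-1}}\ls\|\varpi(0)\|_{H^{N-1}}$. Since $\dive w=0$, the lemma follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:wave}}\label{sec:proof}

We use the local theory of symmetric hyperbolic systems \cite[Chapter 2]{Majda}. Small data in $H^k$, $k\ge N$, have a unique local solution in $C_tH^k$, which continues as long as its $H^N$ norm stays small.

It suffices to prove the existence statements and the bounds for data in $H^\infty$. Indeed, a frequency cutoff does not increase $\ve$ or $\delta$. The corresponding solutions are then bounded in $H^N$, and they converge in $L^2$ on bounded time intervals. The limit inherits the bounds, and it is continuous in $H^N$ by the local theory and uniqueness.

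\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\ve>0$. Let $M\ge2$, and suppose that \eqref{bootstrap} holds on $[0,T]$ with $\delta T\le c_0$. If $M\ve_0$ and $Mc_0$ are small, Lemma~\ref{lem:reduction} and Proposition~\ref{prop:main} give
\[
\|(\rho-1,v)(t)\|_{H^N}\le C_1\ve\big(1+M(Mc_0)^{1/2}\big).
\]
If $\delta=0$, the flow stays irrotational and $w=0$. If $\delta>0$, Lemma~\ref{lem:vorticity} gives
\[
\|w(t)\|_{H^N}\le C_1\delta\le C_1\ve .
\]
Here $C_1\ge1$ is an absolute constant.

First take $M=6C_1$. Then take $c_0\le M^{-3}$ and $\ve_0$ small enough for all the preceding requirements. With these choices, \eqref{bootstrap} holds with $M/2$ in place of $M$. By continuity and the local theory, the solution exists and satisfies \eqref{bootstrap} on every interval $[0,T]$ with $\delta T\le c_0$. This is (ii) when $\delta>0$, and (i) when $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
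For small $q=d\phi$, equation \eqref{wave} is equivalent to the symmetric hyperbolic system
\[
-h^{00}\p_0q_0-2h^{0i}\p_iq_0-h^{ij}\p_iq_j=0,\qquad h^{ij}(\p_0q_j-\p_jq_0)=0,
\]
where $h=\p G/\p q$. We use Section~\ref{sec:setting} with $t=s$, $Y=0$ and $\bd=0$. The equation gives $E(t)\approx\|\p\phi(t)\|_{H^N}$. As long as this quantity is small, Proposition~\ref{prop:main} yields
\[
\sup_tE(t)+\cC+\|\cN\|_{L^2}\ls E(0).
\]
Global existence and the uniform bound follow by continuity. The bounds for $\cC$ and $\cN$ pass to $H^N$ solutions, because in the approximation above $\bL$ converges uniformly and $\bA$ converges weakly on bounded time intervals.

It remains to prove scattering. Let $Z=G(q)-q^\sharp$, so that $(\p_t^2-\Delta)\phi=\p_\alpha Z^\alpha$. Both $Z$ and $\p_tZ$ are sums of null triples with all factors in $\bL$. They therefore lie in $L^2_{t,x}$, and $\|Z(t)\|_{L^2}\to0$ as $t\to\infty$.

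Let $\varphi$ be a free wave with Schwartz data and $\|\p\varphi(0)\|_{L^2}=1$. The current $J(d\varphi)$ is divergence free, and its integral curves have speed at most $1$. By \eqref{Nidentity} and Lemma~\ref{lem:ghost}, $\|\cN(\bL,d\varphi)\|_{L^2_{t,x}}\ls\cC$. Moreover,
\[
(\p_\alpha Z^\alpha)\p_t\varphi=\p_\alpha(Z^\alpha\p_t\varphi)-\p_t(Z\cdot d\varphi)+\p_tZ\cdot d\varphi,\qquad|\p_tZ\cdot d\varphi|\ls\cN\,\cN(\bL,d\varphi).
\]
Hence, for $t_1<t_2$,
\[
\bigg|\Big[\int(\p_t\phi\,\p_t\varphi+\nabla\phi\cdot\nabla\varphi)\,dx\Big]_{t_1}^{t_2}\bigg|\ls\|Z(t_1)\|_{L^2}+\|Z(t_2)\|_{L^2}+\|\cN\|_{L^2(\{t\ge t_1\})}.
\]
The right side is independent of $\varphi$ and tends to $0$ as $t_1\to\infty$. Thus the data of $\phi$ at time $t$, pulled back to time $0$ by the free flow, converge in the energy space. The gradients of these data are bounded in $H^N$, so by interpolation they converge in $H^{N-1}$. The limit defines $\phi_+$.
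\end{proof}

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac, {\it The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, {\it Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772 (2026).

\bibitem{AP} J. Anderson, F. Pasqualotto, {\it Global stability for nonlinear wave equations with multi-localized initial data}, Ann. PDE \textbf{8} (2022).

\bibitem{BH} M. Bordemann, J. Hoppe, {\it The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics}, Phys. Lett. B \textbf{317} (1993), 315--320.

\bibitem{Brendle} S. Brendle, {\it Hypersurfaces in Minkowski space with vanishing mean curvature}, Comm. Pure Appl. Math. \textbf{55} (2002), 1249--1279.

\bibitem{Christodoulou} D. Christodoulou, {\it Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. \textbf{39} (1986), 267--282.

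\bibitem{Hormander} L. H\"ormander, {\it Lectures on nonlinear hyperbolic differential equations}, Springer, Berlin, 1997.

\bibitem{HY3} F. Hou, H. Yin, {\it Delayed singularity formation for the three dimensional compressible Euler equations with non-zero vorticity}, arXiv:2103.03474 (2021).

\bibitem{HY2} F. Hou, H. Yin, {\it Long time existence of smooth solutions to 2D compressible Euler equations of Chaplygin gases with non-zero vorticity}, arXiv:2102.12038 (2021).

\bibitem{IT} M. Ifrim, D. Tataru, {\it Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv preprint (2024).

\bibitem{Klainerman} S. Klainerman, {\it The null condition and global existence to nonlinear wave equations}, Lect. Appl. Math. \textbf{23}, Amer. Math. Soc., Providence, RI, 1986, 293--326.

\bibitem{KM} S. Klainerman, M. Machedon, {\it Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. \textbf{46} (1993), 1221--1268.

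\bibitem{KRT} S. Klainerman, I. Rodnianski, T. Tao, {\it A physical space approach to wave equation bilinear estimates}, J. Anal. Math. \textbf{87} (2002), 299--336.

\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang, P. Yu, {\it Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843 (2026).

\bibitem{Lindblad} H. Lindblad, {\it A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1095--1102.

\bibitem{Majda} A. Majda, {\it Compressible fluid flow and systems of conservation laws in several space variables}, Applied Mathematical Sciences \textbf{53}, Springer, New York, 1984.

\bibitem{Morawetz} C. S. Morawetz, {\it Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968), 291--296.

\bibitem{OpenAI} OpenAI, {\it Finite time blowup for the Euler equation}, preprint (2026).

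\bibitem{Sideris} T. Sideris, {\it Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. \textbf{101} (1985), 475--485.

\bibitem{Smirnov} S. K. Smirnov, {\it Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. \textbf{5} (1994), 841--867.

\bibitem{Stefanov} A. Stefanov, {\it Global regularity for the minimal surface equation in Minkowskian geometry}, Forum Math. \textbf{23} (2011), 757--789.

\end{thebibliography}
\end{document}
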